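# Doubly slice knots with Alexander polynomial 1 and prescribed unknotting and untwisting number

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge1$ we construct infinitely many smoothly doubly slice, amphicheiral knots with Alexander polynomial 1 whose unknotting number, untwisting number and Ma–Qiu index all equal $n$. The lower bound uses no knot homology. It comes from a Borsuk–Ulam argument for a family of $SU(2)$-representations of the knot group. The double branched covers are homology spheres that embed smoothly in $S^4$ and have Dehn surgery number $n$. Their fundamental groups are finitely presented perfect groups of weight $n$.

## 1. Introduction

We work in the smooth category. Let $u(K)$ be the unknotting number of a knot $K\subset S^3$, let $\Delta_K$ be its Alexander polynomial, and let $G_K$ be its group.

A *null-homologous twist* is a $\pm1$-surgery on an unknot that has linking number zero with $K$. The *untwisting number* $\operatorname{tu}(K)$ is the least number of such twists needed to unknot $K$. Allowing all $1/k$-surgeries gives the *surgery description number* $\operatorname{sd}(K)$; see [AIKRT].

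The *weight* of a group is the least number of elements that normally generate it. The *Ma–Qiu index* $\operatorname{mq}(G)$ is the least number of elements whose normal closure in $G$ is $[G,G]$. We put $\operatorname{mq}(K)=\operatorname{mq}(G_K)$; see [MQ, It]. We have
$$\operatorname{mq}(K)\le \operatorname{sd}(K)\le \operatorname{tu}(K)\le u(K).\tag{1}$$
The short proof is recalled in Section 4.

### Previous results

* Lewark's main theorem [Le] states that there is a doubly slice, amphicheiral knot with $\Delta=1$ and unknotting number 5. The proof establishes $u\ge5$ using the knot Floer torsion order of Alishahi–Eftekhary [AE].
* Hom–Lidman–Park [HLP] showed that the $(p,1)$-cable $J$ of a nontrivial knot has torsion order at least $p$. Chen–Zemke–Zhou [CZZ] extended this to other satellites. If the companion has $\Delta=1$, then $J\mathbin\#-J$ is doubly slice and amphicheiral, with $\Delta=1$ and $u\ge p$. So the unboundedness of $u$ on this class already follows from [HLP]. That argument does not determine $u$. Nor can it bound $\operatorname{tu}$, because the torsion order is unbounded on knots with $\operatorname{tu}=1$ [HLP].
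* Using singular instantons, Imori–Park–Taniguchi [IPT, Cor. 1.3] proved $\operatorname{tu}(\mathrm{Wh}(J)\mathbin\#-\mathrm{Wh}(J))=2$ for non-slice strongly quasipositive $J$. I know of no larger lower bound for the untwisting number of a slice knot with $\Delta=1$.
* Chen–Lodha [CL] solved Wiegold's problem by finding finitely generated perfect groups of weight greater than 1. I know of no earlier example proved to have weight greater than 2.
* Daemi–Liu–Miller Eismeier [DLM] proved that Dehn surgery numbers of homology spheres are unbounded, using Frøyshov's instanton invariant $q_3$.

### New results

**Theorem A.** *For every $n\ge1$ there are infinitely many knots $K$ that are smoothly doubly slice and strongly negative amphicheiral, have $\Delta_K=1$, and satisfy*
$$\operatorname{mq}(K)=\operatorname{sd}(K)=\operatorname{tu}(K)=u(K)=n .$$

Thus every positive integer is the exact unknotting number of a knot in Lewark's class. The count does not drop even if crossing changes are replaced by null-homologous twists on any number of strands.

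**Theorem B.** *The double branched cover $\Sigma$ of each knot constructed for Theorem A is an integer homology sphere that embeds smoothly in $S^4$. Both the weight of $\pi_1\Sigma$ and the least number of components in a Dehn surgery description of $\Sigma$ equal $n$. In particular, there are finitely presented perfect groups of every weight $n\geq 1$.*

**Corollary C.** *For every knot $J$ and every $n$, there is a hyperbolic knot $K$ that is smoothly concordant to $J$ and satisfies $\Delta_K=\Delta_J$ and $\operatorname{tu}(K)\ge\operatorname{mq}(K)\ge n$.*

We do not address Lewark's conjecture on the Manolescu–Marengon knots, or the growth of $u$ under repeated connected sums of a fixed knot.

### Method

Section 2 constructs a finitely generated perfect group inside the gauge group of a bundle for which a high power of $w_3$ is nonzero. Section 3 realizes an extension of this group as a quotient of the group of a suitable knot.

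Several ingredients have precedents. Howie [Ho] used equivariant topology of $SO(3)$-representations to bound weight. Fragmentation is a standard tool for groups of diffeomorphisms. González-Acuña [GA] and Johnson [Jo] realized finitely generated groups of weight one as quotients of knot groups. Embedding a surgery on a union of two unlinks in $S^4$ is a classical device; see [GL].

Throughout, $[g,h]=ghg^{-1}h^{-1}$.

## 2. The groups

**Proposition 1.** *For every $n\ge1$ there are a finitely generated perfect group $P$, a semidirect product $\Gamma=P\rtimes\langle t\rangle$ with $\langle t\rangle\cong\mathbb Z$ and $t^2$ central, and elements $z_1,\dots,z_n\in P$, with the following properties.*

1. *The $n$ elements $c_l=[z_ltz_l^{-1},t]$ normally generate $P$.*
2. *The normal closure in $\Gamma$ of any $n-1$ elements of $P$ is a proper subgroup of $P$.*

### A gauge group

Identify $SU(2)$ with the unit quaternions. Let $X=S^{n-1}\times S^{2n-2}$, with points $x=(p,q)$ and $p=(p_1,\dots,p_n)$. The group $V=(\mathbb Z/2)^2$ acts freely on $X$ by changing the signs of $p$ and $q$.

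Let $\mathcal G$ be the group, under pointwise multiplication, of continuous maps $f\colon X\to SU(2)$ such that
$$f(-p,q)=\mathbf i\,f(p,q)\,\mathbf i^{-1},\qquad f(p,-q)=\mathbf j\,f(p,q)\,\mathbf j^{-1}.\tag{2}$$

**Lemma 2.** *For any $f_1,\dots,f_{n-1}\in\mathcal G$ there is a point $x\in X$ at which every $f_r(x)$ lies in $\{\pm1\}$.*

*Proof.* For $n=1$ there is nothing to prove. The quotient $X/V=\mathbb{RP}^{n-1}\times\mathbb{RP}^{2n-2}$ has mod 2 cohomology ring $\mathbb F_2[\xi,\eta]/(\xi^n,\eta^{2n-1})$.

By (2), the $\mathbf i$-, $\mathbf j$- and $\mathbf k$-components of an element of $\mathcal G$ are sections of real line bundles over $X/V$. Their first Stiefel–Whitney classes are $\eta$, $\xi$ and $\xi+\eta$. Let $E$ be the sum of these three bundles.

The imaginary parts of the $f_r$ together form a section of $E^{\oplus(n-1)}$. The top Stiefel–Whitney class of this bundle is
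$$\bigl(\xi\eta(\xi+\eta)\bigr)^{n-1}=\xi^{n-1}\eta^{2n-2}\ne0 .$$
So the section has a zero. ∎

Let $\mathcal G_0\subset\mathcal G$ be the subgroup generated by all $e^{\zeta}$, where $\zeta\colon X\to\operatorname{Im}\mathbb H$ is continuous and satisfies (2). It contains
$$z_l=e^{p_l\mathbf j/4},\qquad c_l=z_l^4=e^{p_l\mathbf j}\qquad(1\le l\le n).$$

### Fragmentation

Cover $X$ by finitely many open sets $O$, called *charts*, so small that:

* $\overline O$ has an open neighbourhood $O'$ whose four $V$-translates are disjoint;
* some coordinate $p_l$ has no zero on $\overline O$.

A continuous map $O'\to SU(2)$ that equals 1 outside a compact set extends uniquely to an element of $\mathcal G$ that equals 1 outside $V\cdot O'$. We identify the map with this extension. If the compact set lies in $O$, we say that the element is *supported in $O$*.

Let $I\subset SU(2)$ be the binary icosahedral group, positioned so that it contains $\mathbf i,\mathbf j,\mathbf k$ and $\omega=(1+\mathbf i+\mathbf j+\mathbf k)/2$. Its only normal subgroups are $1$, $\{\pm1\}$ and $I$.

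For each chart $O$ and each $a\in I$, choose $a_O\in\mathcal G_0$ equal to $a$ on $O$. For example, multiply a logarithm of $a$ by a cutoff function in $O'$ and exponentiate. Let $T$ be the finite set of all the $a_O$. If $f$ is supported in $O$, then $a_Ofa_O^{-1}$ is supported in $O$ and equals $afa^{-1}$ there.

Call an element *elementary* if it has the form $e^{sb}$, where $b\in\{\mathbf i,\mathbf j,\mathbf k\}$ and $s$ is a continuous real function with compact support in a chart. Elementary elements lie in $\mathcal G_0$.

**Lemma 3.** *The group $\mathcal G_0$ is generated by the elementary elements. It is normally generated by $c_1,\dots,c_n$.*

*Proof.* Choose a $V$-invariant partition of unity $(\chi_O)$ subordinate to the sets $V\cdot O$. For every $k\geq1$ we have
$$e^\zeta=\prod_O\bigl(e^{\chi_O\zeta/k}\bigr)^k.$$
Hence, for any neighbourhood $\Omega$ of $1\in SU(2)$, the group $\mathcal G_0$ is generated by elements that are supported in a single chart and take values in $\Omega$. It suffices to treat such an element $f$, supported in $O$, with $\Omega$ small.

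The map $(s_1,s_2,s_3)\mapsto e^{s_1\mathbf i}e^{s_2\mathbf j}e^{s_3\mathbf k}$ is a local diffeomorphism at $0$. Composing $f$ with its local inverse writes $f$ as a product of three elementary elements. This proves the first claim.

For the second claim, choose $l$ such that $p_l$ has no zero on $\overline O$. For $0<|\phi|<\pi$, conjugation by $e^{\phi\mathbf j}$ is a nontrivial rotation of the plane spanned by $\mathbf i$ and $\mathbf k$. So there is a unique $v_\phi$ in this plane with
$$v_\phi-e^{\phi\mathbf j}v_\phi e^{-\phi\mathbf j}=\mathbf i,$$
and it depends smoothly on $\phi$. The curve $\gamma_\phi(s)=[e^{sv_\phi},e^{\phi\mathbf j}]$ has $\gamma_\phi(0)=1$ and $\gamma_\phi'(0)=\mathbf i$.

Conjugation by $\omega$ permutes $\mathbf i,\mathbf j,\mathbf k$ cyclically. Therefore
$$\Psi_\phi(s_1,s_2,s_3)=\gamma_\phi(s_1)\cdot\omega\gamma_\phi(s_2)\omega^{-1}\cdot\omega^2\gamma_\phi(s_3)\omega^{-2}$$
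has invertible derivative at $0$.

Apply the inverse function theorem with the parameter $\phi$ ranging over the compact set $p_l(\overline O)$. If $\Omega$ is small, we obtain continuous functions $s_1,s_2,s_3$ on $O$ that vanish wherever $f=1$ and satisfy $f=\Psi_{p_l}(s_1,s_2,s_3)$. Put $h_r=e^{s_rv_{p_l}}\in\mathcal G_0$. Then
$$f=[h_1,c_l]\cdot\omega_O[h_2,c_l]\omega_O^{-1}\cdot\omega_O^2[h_3,c_l]\omega_O^{-2},$$
because both sides are supported in $O$ and agree there. So $f$ lies in the normal closure of $c_l$. ∎

### Proof of Proposition 1

By Lemma 3, each element of $T$ is a product of $\mathcal G_0$-conjugates of the $c_l^{\pm1}$. Fix such expressions. Let $S\subset\mathcal G_0$ be the finite set consisting of $T$, the $z_l$, and all the conjugating elements used.

Write each element of $S$ as a product of elementary elements. List the elementary elements that occur as $h_1^2,\dots,h_R^2$, where $h_r=e^{s_rb_r}$ is supported in the chart $O_r$. Define
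$$g_r(a)=[h_r,a_{O_r}]\quad(a\in I),\qquad P=\langle\, g_r(a): 1\le r\le R,\ a\in I\,\rangle .$$
The group $P$ is finitely generated. The element $g_r(a)$ is supported in $O_r$ and equals $[h_r,a]$ there.

If $a\in\{\mathbf i,\mathbf j,\mathbf k\}$ differs from $b_r$, then $a$ anticommutes with $b_r$, so $g_r(a)=h_r^2$. Hence $S\subset P$. Let $N$ be the normal closure of $c_1,\dots,c_n$ in $P$. By the choice of $S$ we have $T\subset N$.

For $a,a'\in I$, a computation on $O_r$ gives
$$g_r(aa')=g_r(a)\cdot a_{O_r}\,g_r(a')\,a_{O_r}^{-1}.$$
Since $a_{O_r}\in N$, the map $g_r$ induces a homomorphism $I\to P/[P,N]$. This homomorphism kills the noncentral element $b_r$, because $h_r$ commutes with $b_r$ on $O_r$. It is therefore trivial.

This holds for every $r$, so $P=[P,N]$. Consequently $P$ is perfect and $P=N$.

The formula $\theta(f)=\mathbf if\mathbf i^{-1}$ defines an automorphism of $\mathcal G$ with $\theta^2=1$. On elements supported in a chart $O$ it agrees with conjugation by $\mathbf i_O\in P$. Hence $\theta(P)=P$. Let $\Gamma=P\rtimes\langle t\rangle$, where $tft^{-1}=\theta(f)$. Then $t^2$ is central.

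Since $\theta(z_l)=z_l^{-1}$, we get
$$[z_ltz_l^{-1},t]=[z_l^2t,t]=z_l^4=c_l .$$
This proves part 1.

Given $n-1$ elements of $P$, choose $x=(p,q)$ as in Lemma 2. They all lie in
$$P_x=\{f\in P: f(x)=\pm1\},$$
which is normal in $\Gamma$. Some $p_l$ is nonzero, and then $z_l\notin P_x$. This proves part 2. ∎

## 3. The knots

**Proposition 4.** *Let $\Gamma=P\rtimes\langle t\rangle$, with $P$ finitely generated and perfect and $\langle t\rangle\cong\mathbb Z$. Let $z_1,\dots,z_n\in P$, and suppose that $P$ is the normal closure in $\Gamma$ of the elements $c_l=[z_ltz_l^{-1},t]$.*

*Then there is a doubly slice, strongly negative amphicheiral knot $K$ with $\Delta_K=1$ and $u(K)\le n$, together with an epimorphism $G_K\to\Gamma$ that sends a meridian to $t$.*

We begin with a symmetric surgery picture of the unknot and insert pure braids into it. The braids are iterated commutators, so they become trivial when suitable strands are erased. Because $P$ is perfect, such commutators can still represent any element of $P$.

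### Step 1. Tongues

Write $S^3=\mathbb R^3\cup\{\infty\}$ and $\tau(x)=-x$. Let $U$ be the $x_1$-axis together with $\infty$. The involution $\tau$ reverses the orientations of both $S^3$ and $U$. We call objects in $\{x_1>0\}$ *right* and their $\tau$-images *left*.

A *tongue* is an embedded disk that meets $U$ in exactly an arc $\sigma$ of its boundary and one transverse interior point. The rest of its boundary is its *free edge*. *Retracting* the tongue means replacing $\sigma$ by the free edge. This is one crossing change, since $\sigma$ passes through $U$ once as it sweeps across the disk.

A *cross-cut* is a properly embedded arc in the tongue that has both ends in the interior of $\sigma$ and separates the interior intersection point from the free edge.

Let $x$ and $y$ be meridians of $U$ at $\sigma$ and at the interior point, connected along the tongue. Consider a loop that encircles a cross-cut, running along it on one side of the tongue and returning on the other. Its two halves represent $y$ and $xy^{-1}x^{-1}$, for suitable orientations. Thus the loop represents $[y,x]^{\pm1}$ up to conjugacy.

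Choose $n$ disjoint right balls centred on $U$. In the $l$-th ball, let $H_l$ be a tongue shaped as a thin strip along a semicircle with both ends on $U$. It is attached to $U$ at one end and pierced by $U$ near the other.

Retracting $H_l$ ties a twisted double of the unknot into $U$. Choose the twisting of the strip so that this double is untwisted, and hence trivial. Then the knot $U'$ obtained from $U$ by retracting $H_1,\dots,H_n$ is an unknot.

Let $H$ be the union of the $2n$ tongues $H_l$ and $\tau H_l$.

### Step 2. Hopf pairs

Suppose $P$ is generated by $r$ elements. We place $m=2n+r$ Hopf links on the right. They miss $H$ and lie in disjoint balls that miss $U$. Each has one component labelled $A$ and one labelled $B$.

* For each $l$, take two Hopf links, each consisting of a small circle around the strip $H_l$ and a tiny meridian of that circle. Label the encircling circle $A$ in one link and $B$ in the other.
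* Take $r$ further Hopf links, away from the tongues.

Add the $\tau$-images of these links, with the labels exchanged. We obtain Hopf pairs $A_i^0\cup B_i^0$ for $1\le i\le 2m$. Their unions $A^0$ and $B^0$ satisfy $\tau A^0=B^0$. Each of the $2n$ tongues is encircled by exactly one component of $A^0$.

Enclose the components of $A^0$ in disjoint small balls missing $U$. Do this so that each tongue passes once through the ball of its encircling component and misses the other balls. Base all meridians by paths outside these balls. Then
$$F=\pi_1\bigl(S^3\setminus(U\cup A^0)\bigr)$$
is free on a meridian $\mu$ of $U$ and meridians $a_j$ of the $A^0_j$.

If $A_j^0$ encircles a tongue, then by Step 1 a loop around a cross-cut of that tongue is conjugate in $F$ to
$$[a_j\mu a_j^{-1},\mu]^{\pm1}.\tag{3}$$

Define an epimorphism $\rho\colon F\to\Gamma$ as follows.

* Send $\mu$ to $t$.
* Send $a_j$ to $z_l$ if $A_j^0$ encircles $H_l$ or $\tau H_l$.
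* Send the $a_j$ of the $r$ further right pairs to generators of $P$.
* Send all other $a_j$ to 1.

### Step 3. Boxes

Choose embedded disks $D_1,\dots,D_{2m}$ with the following properties.

* The $4m$ disks $D_i$ and $\tau D_i$ are pairwise disjoint.
* $D_i$ meets $B^0$ in a single point $b_i\in B_i^0$, each component of $A^0$ in one point, and each tongue in one cross-cut. It meets $U$ in the ends of these cross-cuts and in one further point. All intersections are transverse.
* The group $\Phi_i=\pi_1\bigl(D_i\setminus(U\cup A^0\cup H),b_i\bigr)$ maps onto $F$. Here we fix a path from the base point of $F$ to $b_i$.

To construct the $D_i$, take small transverse disks at the required points and thin transverse disks around the required cross-cuts. Choose them so that they and their $\tau$-images are all disjoint. For each $i$, join the small disk at $b_i$ to the other small disks of $D_i$ by arcs, and thicken the arcs to strips.

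An arc can be pushed off a tongue across the free edge, and off a small disk across its boundary. So the arcs can avoid all these objects while lying in any prescribed homotopy classes in $S^3\setminus(U\cup A^0)$. Prescribe the classes so that the image of $\Phi_i$ contains $\mu$ and all the $a_j$. In general position, the arcs and their $\tau$-images are disjoint and miss $B^0$.

Thicken $D_i$ to a thin box $Q_i=D_i\times[0,1]$ that meets $U$, $A^0$, $B^0$ and $H$ in products.

### Step 4. Braiding

In $\Phi_i$, consider the normal closures

* $N_1$ of the loops around the right components of $A^0$;
* $N_2$ of the loops around the left components of $A^0$;
* $N_3$ of the loops around the cross-cuts of the right tongues;
* $N_4$ of the loops around the cross-cuts of the left tongues.

The composite $\Phi_i\to F\to\Gamma$ is onto. So the image of each $N_k$ is a normal subgroup of $\Gamma$, and it lies in $P$. The images of $N_1$ and $N_2$ contain all the $z_l$, hence all the $c_l$. The images of $N_3$ and $N_4$ contain all the $c_l$ by (3). Thus each $N_k$ maps onto $P$.

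Since $P$ is perfect, the subgroup
$$M_i=\bigl[[N_1,N_2],[N_3,N_4]\bigr]\ \subset\ N_1\cap N_2\cap N_3\cap N_4$$
also maps onto $P$.

Let $\beta_i\in F$ be the class of $B_i^0$, based at $b_i$ and oriented upwards through $Q_i$. It is conjugate to $a_i^{\pm1}$, so $\rho(\beta_i)\in P$. Choose $v_i\in M_i$ with
$$\rho(v_i\beta_i)=1.\tag{4}$$

Represent $v_i$ by a smooth loop that is constant near its ends. Let $B_i$ be obtained from $B_i^0$ by replacing $\{b_i\}\times[0,1]\subset Q_i$ with the graph $\{(v_i(s),s)\}$. Then $B_i$ represents $v_i\beta_i$ in $F$. Put
$$B=\bigcup_i B_i,\qquad A=\tau B .$$
The link $A$ differs from $A^0$ only in the boxes $\tau Q_i$. So $U\cup A\cup B$ is a $\tau$-invariant link, and $A\cup B$ misses the tongues.

**Lemma 5.**

1. *$U\cup A$ and $U\cup B$ are unlinks.*
2. *$U'\cup A\cup B$ is isotopic to $U'\cup A^0\cup B^0$, preserving labels. In particular, $A\cup B$ is a split union of Hopf pairs.*
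3. *There is a diffeomorphism $\psi$ of $S^3$ that fixes $U$ and takes $A$ to $A^0$, such that $\psi(B_i)$ is homotopic to $B_i$ in $S^3\setminus(U\cup A^0)$ for every $i$.*

*Proof.* Suppose we erase some vertical strands in $Q_i$, and $v_i$ becomes null-homotopic in the complement of the remaining punctures of $D_i$. Then the graphs of a null-homotopy straighten the braided strand. This isotopy extends to an ambient isotopy of the box that fixes its boundary and the remaining strands.

Since $v_i$ lies in every $N_k$, we can straighten the strand after erasing any one of the following four sets:

* the right $A$-strands;
* the left $A$-strands;
* the strands of $U$ that bound right tongues;
* the strands of $U$ that bound left tongues.

By symmetry the same holds in $\tau Q_i$, with $A$ and $B$ exchanged.

(1) After erasing $A$, we can straighten $B$ to $B^0$ in the complement of $U$. The link $U\cup B^0$ is an unlink. Applying $\tau$ gives the claim for $U\cup A$.

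(2) The free edges of the tongues miss all the boxes. So passing from $U$ to $U'$ erases, in every box, the strands that bound right tongues, and adds nothing. We can therefore straighten the strands in all $4m$ boxes.

(3) Consider a box $Q=\tau Q_k$. It contains one braided strand $\alpha$ of $A$, whose straight version we call $\alpha^0$. It also contains one vertical strand of each component of $B$. On $Q$, define $\psi$ by straightening $\alpha$ with $B$ erased. Outside the boxes $\tau Q_k$, let $\psi$ be the identity.

Let $s$ be a strand of $B$ in $Q$. Choose a path $\lambda$ in $\partial Q$ that is homotopic to $s$, relative to its ends, in the product $Q\setminus(U\cup\alpha^0)$.

Erasing all $B$-strands except $s$ erases either all the right ones or all the left ones. So some diffeomorphism of $Q$ fixes $\partial Q$, $U$ and $s$ and takes $\alpha^0$ to $\alpha$. Hence $s\simeq\lambda$ also in $Q\setminus(U\cup\alpha)$.

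Applying $\psi$, which fixes $\lambda$, gives $\psi(s)\simeq\lambda\simeq s$ in $Q\setminus(U\cup\alpha^0)$. This holds for every strand of $B$ in every box $\tau Q_k$, which proves (3). ∎

### Step 5. Proof of Proposition 4

Let $Y$ be the result of $0$-surgery on all components of $A\cup B$. By Lemma 5(2), $Y\cong S^3$. Let $K\subset Y$ be the image of $U$. We check the five required properties.

**Amphicheirality.** The involution $\tau$ exchanges $A$ and $B$ and preserves the zero slopes. So it extends to an orientation-reversing involution of $Y$. This involution preserves $K$ and reverses its orientation. Thus $K$ is strongly negative amphicheiral.

**Unknotting.** The tongues miss $A\cup B$, so they persist in $Y$. Retracting $H_1,\dots,H_n$ performs $n$ crossing changes on $K$ and produces the image of $U'$.

By Lemma 5(2), this knot is obtained from $U'$ by $0$-surgery on $A^0\cup B^0$. In each Hopf pair, one component is a $0$-framed meridian of the other and links nothing else. A slam-dunk [GS, §5.3] deletes the pair without changing $U'$. Since $U'$ is unknotted, $u(K)\le n$.

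**The epimorphism.** Consider the surjection
$$\pi_1\bigl(S^3\setminus(U\cup A\cup B)\bigr)\longrightarrow\pi_1\bigl(S^3\setminus(U\cup A)\bigr)\xrightarrow{\ \psi_*\ }F\xrightarrow{\ \rho\ }\Gamma .$$
It kills the zero-framed longitudes of $A$, because $U\cup A$ is an unlink. It kills the longitudes of $B$ by Lemma 5(3) and (4). So it factors through $G_K$, and it sends a meridian of $K$ to $t$.

**The Alexander polynomial.** The infinite cyclic cover of $S^3\setminus U$ is $\mathbb R^3$, and all components of $A\cup B$ lift to closed curves in it. The Alexander module of $K$ is presented by the Hermitian matrix of equivariant linking numbers of the lifted framed curves [Ro, §7C].

By Lemma 5(1) and the zero framings, the $A$–$A$ and $B$–$B$ blocks vanish. So the matrix has the form
$$\begin{pmatrix}0&\overline C^{\,T}\\ C&0\end{pmatrix}.$$
The $i$-th row of $C$ is the class of a lift of $B_i$ in $H_1(\mathbb R^3\setminus\widetilde A)$, where $\widetilde A$ is the preimage of $A$.

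Via $\psi$, this homology group is $N/[N,N]$, where $N\subset F$ is the normal closure of the $a_j$. It is the free $\mathbb Z[t^{\pm1}]$-module on the $a_j$. By Lemma 5(3), the class of the lift is that of $v_i\beta_i$, up to a unit.

Now $v_i\in[N_1,N_2]$ maps into $[N,N]$, and $\beta_i$ is conjugate to $a_i^{\pm1}$. So $C$ is diagonal with entries of the form $\pm t^e$. The presentation matrix is invertible, and $\Delta_K=1$.

**Double sliceness.** Write $S^4=B^4_+\cup B^4_-$. By Lemma 5(1), the components of $U\cup A$ bound disjoint disks in $S^3$. Push them into $B^4_+$, obtaining a disk $E_+$ for $U$ and disks $E_A$ for $A$. In the same way, obtain disjoint disks $E_-$ and $E_B$ in $B^4_-$ for $U\cup B$.

The sphere $E_+\cup E_-$ is unknotted, being the union of two standard disks for $U$. Put
$$W=\bigl(B^4_+\setminus\operatorname{int}\nu E_A\bigr)\cup\nu E_B\ \subset S^4,$$
where $\nu$ denotes a thin tubular neighbourhood. Then $\partial W=Y$, and $Y$ meets $E_+\cup E_-$ transversely in $K$.

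The manifold $W$ has a Kirby diagram with dotted circles $A$ and $0$-framed 2-handles along $B$ [GS, §5.4]. By Lemma 5(2), these handles cancel in pairs, so $W$ is a smooth 4-ball. By the disk theorem, an isotopy of $S^4$ takes $W$ to a hemisphere. Hence $K$ is an equatorial cross-section of an unknotted 2-sphere, that is, $K$ is doubly slice. ∎

## 4. Proofs of the main results

An epimorphism maps the commutator subgroup onto the commutator subgroup. So $\operatorname{mq}$ cannot increase on passing to a quotient group. The same is true of weight.

**Proof of (1).** A crossing change is a null-homologous twist, so only the first inequality needs an argument. Suppose that $J$ is obtained from $K$ by $1/k$-surgery on an unknot $C$ with $\operatorname{lk}(C,K)=0$.

The surgery slope represents an element $g\in[G_K,G_K]$, and $G_K/\langle\!\langle g\rangle\!\rangle$ is a quotient of $G_J$. Its commutator subgroup is therefore normally generated by $\operatorname{mq}(J)$ elements. Lifts of these elements, together with $g$, normally generate $[G_K,G_K]$.

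Hence $\operatorname{mq}(K)\le\operatorname{mq}(J)+1$. Since the unknot has $\operatorname{mq}=0$, induction gives $\operatorname{mq}(K)\le\operatorname{sd}(K)$. ∎

**Proof of Theorem A.** Apply Proposition 4 to the group $\Gamma$ of Proposition 1. The resulting knot $K$ is doubly slice and strongly negative amphicheiral, and $\Delta_K=1$. Since $[\Gamma,\Gamma]=P$, Proposition 1(2) and (1) give
$$n\le\operatorname{mq}(\Gamma)\le\operatorname{mq}(K)\le\operatorname{sd}(K)\le\operatorname{tu}(K)\le u(K)\le n.\tag{5}$$

To obtain infinitely many knots, let $\mathfrak A$ be the alternating group on five letters. Put $s=(12)(34)$, and choose $z\in\mathfrak A$ with $zsz^{-1}=(12)(35)$. Then $[zsz^{-1},s]\ne1$. For $k\ge1$ put
$$P_k=P\times\mathfrak A^k,\qquad\Gamma_k=P_k\rtimes\langle t\rangle,$$
where $t$ acts on $P$ as before and on each copy of $\mathfrak A$ by conjugation by $s$. Replace $z_l$ by $(z_l,z,\dots,z)$.

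Let $N$ be the normal closure in $\Gamma_k$ of the corresponding $n$ commutators. It projects onto every direct factor $R$ of $P_k$. So it contains $[N,R]=[R,R]=R$ for each factor, and $N=P_k$.

Proposition 4 now gives a knot $K_k$ whose group maps onto $\Gamma_k$, and hence onto $\Gamma$. So (5) holds for $K_k$.

The group of $K_k$ has at least $k$ distinct homomorphisms to $\mathfrak A$: send $t$ to $s$ and project to one of the $k$ factors. A single knot group has only finitely many homomorphisms to $\mathfrak A$. Hence the $K_k$ include infinitely many knot types. ∎

**Proof of Theorem B.** Since $\Delta_K=1$, the cover $\Sigma$ is an integer homology sphere. In particular, $\pi_1\Sigma$ is finitely presented and perfect. Since $K$ is doubly slice, $\Sigma$ embeds in the double cover of $S^4$ branched along an unknotted sphere, which is $S^4$.

The epimorphism $G_K\to\Gamma$ induces an epimorphism
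$$G_K/\langle\!\langle\mu^2\rangle\!\rangle\longrightarrow\Gamma/\langle t^2\rangle=P\rtimes\mathbb Z/2 .$$
The index-two subgroup of the source is $\pi_1\Sigma$, and it maps onto $P$. By Proposition 1(2), $\pi_1\Sigma$ has weight at least $n$.

A crossing change alters the double branched cover by Dehn surgery on a knot; this is the Montesinos trick [Mo]. So $\Sigma$ is obtained by Dehn surgery on an $n$-component link in $S^3$.

Finally, the fundamental group of any surgery on a $k$-component link is normally generated by $k$ meridians. So the weight is at most the surgery number, and both equal $n$. ∎

**Proof of Corollary C.** Silver and Whitten [SW, Thm. 2.2] prove that every knot $L$ is smoothly concordant to a hyperbolic knot that has the same Alexander module and whose group maps onto $G_L$.

Apply this to $L=J\mathbin\#K_0$, where $K_0$ is a knot from Theorem A. The knot $L$ is concordant to $J$, it has $\Delta_L=\Delta_J$, and $G_L$ maps onto $G_{K_0}$. So the resulting hyperbolic knot has $\operatorname{mq}\ge n$, and (1) finishes the proof. ∎
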